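\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\n}{\nabla}
\newcommand{\p}{\varphi}
\newcommand{\ep}{\varepsilon}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\tr}{Tr}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title[Convex hypersurfaces and the Levi flow]{Convex hypersurfaces moving by the trace of the Levi form}
\author{Claude}
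\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every closed, strictly convex real hypersurface of $\C^{n+1}$ remains smooth and strictly convex under the degenerate parabolic flow of Huisken and Klingenberg until it has contracted to a point. If the hypersurface is the unit sphere of a complex norm, the point is round. Roundness fails without the circle symmetry: on a neighbourhood of this class the rescaled flow converges smoothly to an ellipsoid $\{|z|^2+\re Q(z)=1\}$, and on a non-empty open set of initial data this ellipsoid is not a sphere.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $M=M^{2n+1}$, $n\geq1$, be a smooth, closed, connected manifold, and let $J$ be the complex structure of $\C^{n+1}$. For an embedding of $M$ into $\C^{n+1}$ with outer normal $\nu$ and second fundamental form $h$, put $\xi=J\nu$. The complex tangent bundle is $\cH=\xi^{\perp}\subset TM$, and the Levi form on $\cH$ is $X\mapsto h(X,X)+h(JX,JX)$. Its trace over a unitary frame is
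\[
L=\tr_{\cH}h=H-h(\xi,\xi),
\]
where $H$ is the mean curvature. We consider families of embeddings $x\colon M\times[0,T)\to\C^{n+1}$ with
\begin{equation}\label{Flow}
\dot x=-L\nu .
\end{equation}
We write $M_t=x(M,t)=\partial\Omega_t$ and denote the smallest principal curvature by $\kappa_1$. Strict convexity means $\kappa_1>0$.

Equation \eqref{Flow} is the counterpart of mean curvature flow in CR geometry. Huisken and Klingenberg \cite{HK} proved short time existence and studied the effect of the flow on pseudoconvexity. For mean curvature flow, the basic global result is Huisken's theorem \cite{Huisken}: convex hypersurfaces shrink smoothly to points, and they become round as they do so. To our knowledge, neither assertion has been established for \eqref{Flow}. The equation has no diffusion in the direction $\xi$, this direction moves with the solution, and the speed does not involve $h(\xi,\xi)$. Thus a convex solution might conceivably form an edge while its speed stays bounded.

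Our first theorem shows that this does not happen.

\begin{thm}\label{Point}
Let $M_0\subset\C^{n+1}$ be a smooth, closed, strictly convex hypersurface. Then \eqref{Flow} has a unique smooth solution starting from $M_0$ on a maximal interval $[0,T)$, and $T<\infty$. The function $\min_{M_t}\kappa_1$ is non-decreasing, and $M_t$ converges to a point $o$ as $t\to T$.
\end{thm}

Spheres shrink with radius $\sqrt{4n(T-t)}$, so the shape of the final point is described by
\[
\tilde M_t=\frac{M_t-o}{\sqrt{4n(T-t)}}.
\]

\begin{rem}\label{Ellipsoids}
The second assertion of Huisken's theorem cannot hold for \eqref{Flow} without a further hypothesis. The reason is elementary, and we claim no novelty for it. Let $Q$ be a holomorphic quadratic form with $|Q(z)|<|z|^2$ for $z\neq0$, and put
\[
E_Q=\{z\in\C^{n+1}\colon |z|^2+\re Q(z)=1\}.
\]
The Hessian of $\re Q$ has trace zero on every complex subspace. Hence $\sqrt{1-4nt}\,E_Q$ solves \eqref{Flow}; see \eqref{Scalar}. These ellipsoids can be arbitrarily eccentric.
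\end{rem}

A hypersurface is \emph{circular} if it is invariant under $z\mapsto e^{i\theta}z$ for all real $\theta$. The closed, convex, circular hypersurfaces are exactly the unit spheres of complex norms on $\C^{n+1}$, and $E_Q$ is circular only for $Q=0$. In this class we obtain the whole of Huisken's theorem, in all dimensions and with no pinching assumption.

\begin{thm}\label{Round}
Let $M_0\subset\C^{n+1}$ be smooth, closed, strictly convex and circular. Then $\min_{M_t}\kappa_1/L$ is non-decreasing, and $\tilde M_t$ converges smoothly to the unit sphere as $t\to T$.
\end{thm}

In particular, spheres are the only closed, strictly convex, circular hypersurfaces that shrink homothetically. When the symmetry is slightly broken, the ellipsoids of Remark \ref{Ellipsoids} account for all limits.

\begin{thm}\label{Ellipsoidal}
In the space of smooth, closed, strictly convex hypersurfaces of $\C^{n+1}$ there is a $C^\infty$-open set $\mathcal U$, containing all circular ones, with the following properties.
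\begin{enumerate}
\item For every $M_0\in\mathcal U$ there is a $Q$ such that $\tilde M_t\to E_Q$ smoothly as $t\to T$.
\item The initial data for which $Q\neq0$ contain an open subset of $\mathcal U$ whose closure contains the unit sphere.
\end{enumerate}
\end{thm}

\begin{rem}
We do not determine the limit shape for initial data outside $\mathcal U$. It is natural to ask whether it is always one of the $E_Q$, and we leave this question open.
\end{rem}

\subsubsection*{Earlier work}
The closest earlier work is \cite{HK}. A weak formulation of the flow in $\C^2$ is due to Slodkowski and Tomassini \cite{ST}. It was developed by Tomassini for graphs with fixed boundary \cite{Tom1} and for subsets of the projective plane \cite{Tom2}. The local regularity theory of parabolic equations of Levi type was studied by Montanari \cite{Montanari} and by Citti and Montanari \cite{CM}; for the elliptic equation see \cite{CLM}. Contraction of convex hypersurfaces to points is known for wide classes of speeds, cf.\ \cite{Andrews94,AMZ,Tso}. Those speeds are strictly increasing symmetric functions of the principal curvatures, which $L$ is not.

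\subsubsection*{The method}
Because $\cH$ depends on the normal, the evolution equation of $h$ contains a term which is linear in $\n h$, has no sign, and is not a transport term. We treat it by the tensor maximum principle of Hamilton \cite{Hamilton}, using Andrews' observation \cite{Andrews07} that the null eigenvector may be extended with any first derivative. This replaces the direction $\xi$ in the bad term by an arbitrary vector $W$, at a cost of lower order; see Lemma \ref{Touch}. The choice $W=0$, together with Tso's speed estimate \cite{Tso}, gives Theorem \ref{Point}. On a circular hypersurface we take $W=\kappa_1Jx$. The derivative of $h$ in this direction is determined by the symmetry, and all remaining terms combine to
\[
\cL\kappa_1\geq4\kappa_1^3\,|\nu-\kappa_1x|^2
\]
in the viscosity sense, where $\cL$ is the linearized operator. This gives both the pinching estimate and the rigidity needed for Theorem \ref{Round}. Theorem \ref{Ellipsoidal} follows from an energy estimate in a variable in which the ellipsoids $E_Q$ lie in an affine space.

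\section{Background and notation}

\subsection*{Real hypersurfaces}
We write $\ip{\cdot}{\cdot}$ for the real inner product, $D$ for the Euclidean derivative and $\n$ for the Levi-Civita connection of the hypersurface under consideration. The Weingarten map is $A=D\nu$. A selfadjoint endomorphism and its bilinear form are identified where convenient. By the Codazzi equation, $\n h$ is totally symmetric.

Let $P\colon TM\to\cH$ be the orthogonal projection and $\p=JP$. Then $\p$ is skew-adjoint and $JX=\p X-\ip{X}{\xi}\nu$. Since $J$ is parallel, taking tangential parts of derivatives gives
\begin{equation}\label{Structure}
\n_X\xi=\p AX,\qquad(\n_X\p)Y=\ip{Y}{\xi}AX-h(X,Y)\xi .
\end{equation}
For an orthonormal basis $e_1,\dots,e_{2n}$ of $\cH$ we put
\[
\Delta_{\cH}=\sum_a\n^2_{e_a,e_a},\qquad q=\sum_a|Ae_a|^2,\qquad V=2\p A\xi,
\]
and
\[
\cL=\partial_t-\Delta_{\cH}-\n_V-q .
\]
Note that $q\geq L^2/2n$. The support function is $s=\ip{x}{\nu}$.

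\subsection*{The scalar equation}
Let $\Sp=\Sp^{2n+1}$ be the unit sphere. Functions on $\Sp$ are extended to be homogeneous of degree two. For $y\neq0$ let $P_y$ be the orthogonal projection of $\C^{n+1}$ onto $(\C y)^\perp$.

If $s>0$, then $\Omega_t=\{u<1\}$ for a positive function $u(\cdot,t)$ on $\Sp$. On $M_t$ we have $L|Du|=\tr(P_{Du}D^2u)$. Up to tangential diffeomorphisms, \eqref{Flow} is therefore equivalent to
\begin{equation}\label{Scalar}
\partial_tu=\cA_uu,\qquad\text{where}\quad\cA_uv=u\tr(P_{Du}D^2v).
\end{equation}
At $z\in\Sp$ we have $D^2v=\n^2v+\n v\otimes z+z\otimes\n v+2v\,\mathrm{Id}$. Hence
\begin{equation}\label{Coefficients}
\cA_uv=a^{ij}\n_{ij}v+b^i\n_iv+4nuv,\qquad a(X,X)=u|P_{Du}X|^2,
\end{equation}
where $a$ and $b$ are smooth, $U(n+1)$-equivariant functions of $(z,u,\n u)$. The kernel of $a$ is $T_z\Sp\cap\C Du$, which is a line because $\ip{Du}{z}=2u>0$. So $a$ has constant rank, and $\sigma=a^{1/2}$ is also a smooth, equivariant function of $(z,u,\n u)$.

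The difference of two smooth solutions of \eqref{Scalar} satisfies a linear, degenerate parabolic equation with bounded coefficients. Thus the comparison principle holds, solutions are unique, and unitary symmetries are preserved.

We need to know that a bound on the curvature alone suffices to continue the flow. We include a proof, which also recovers short time existence \cite{HK} in our setting. It follows the Bernstein method for degenerate equations, cf.\ \cite{OR}.

\begin{lemma}\label{Continuation}
For every smooth, positive $u_0$, equation \eqref{Scalar} has a smooth solution for a short time. If a smooth solution on $[0,t_1)$, $t_1<\infty$, satisfies
\[
\|u\|_{C^2}+\|u^{-1}\|_{C^0}\leq C_0,
\]
then $\|u\|_{C^k}$ is bounded in terms of $n,k,C_0,t_1$ and $\|u_0\|_{C^k}$ for every $k$, and the solution extends beyond $t_1$.
\end{lemma}

\begin{proof}
We prove the estimates first. Write the equation as $\partial_tu=a^{ij}\n_{ij}u+\beta$, where $a,\beta$ depend on $(z,u,p)$ with $p=\n u$. Put
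\[
Y=\partial_pa^{ij}\n_{ij}u+\partial_p\beta,\qquad\cP=\partial_t-a^{ij}\n_{ij}-\n_Y,
\]
and let $U_k=1+|\n^ku|^2$ and $d_k=|\sigma\n(\n^ku)|$, with $\sigma$ acting on the outermost derivative.

Let $k\geq2$, suppose that the derivatives of order at most $\max(2,k-1)$ are bounded, and differentiate the equation $k$ times. Commuting derivatives on $\Sp$ produces errors of two orders less. The only terms of order $k+1$ in $\cP\n^ku$ have the form $\n a^{ij}\,\n^{k-1}\n_{ij}u$. Since $\n a=\sigma\n\sigma+(\n\sigma)\sigma$, they are bounded by $C(1+d_k)$. All other terms are bounded by $CU_k^{1/2}$, except for $\n^2a^{ij}\,\n\n_{ij}u$ when $k=3$. Using $a=\sigma^2$ again, that term is bounded by $C(1+d_2)U_3^{1/2}$. Therefore
\[
\cP U_k\leq-d_k^2+CU_k\quad(k\neq3),\qquad\cP U_3\leq-d_3^2+C(1+d_2)U_3 .
\]
Let $G=(B+U_2)U_3$ with $B=32\sup U_2$. We have
\[
2|a(\n U_2,\n U_3)|\leq8(U_2U_3)^{1/2}d_2d_3\leq\tfrac12U_3d_2^2+Bd_3^2,
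\]
and so
\[
\cP G\leq\big(C(1+d_2)-\tfrac12d_2^2\big)U_3\leq CG .
\]
The maximum principle bounds $U_3$, and then each $U_k$ by induction.

For existence, add $\ep\Delta u$, $0<\ep\leq1$, to the right-hand side of \eqref{Scalar}. The above inequalities hold for $\cP-\ep\Delta$, with constants independent of $\ep$. Moreover, for $F=u^{-1}+u+|\n u|^2+U_2$, a bound on $F$ gives an upper bound on $(\cP-\ep\Delta)F$. So $F$ stays bounded for a time independent of $\ep$, and we may let $\ep\to0$. Finally, a solution with all derivatives bounded on $[0,t_1)$ has a smooth limit at $t_1$, from which it can be restarted.
\end{proof}

\section{Evolution equations}

\subsection*{Speed, support function and Weingarten map}

\begin{lemma}\label{Evolution}
Along \eqref{Flow} we have
\begin{equation}\label{Ev-L}
\cL L=0,\qquad\cL s=-2L,
\end{equation}
and, for every tangent vector $X$,
\begin{equation}\label{Ev-A}
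\begin{split}
\ip{(\cL A)X}{X}={}&-4\n h(X,\xi,\p AX)-2h(\p AX,\p AX)\\
&+2h(\xi,\xi)|AX|^2-2h(X,\xi)\ip{A\xi}{AX}.
\end{split}
\end{equation}
\end{lemma}

\begin{proof}
As for any normal variation,
\[
\dot g=-2Lh,\qquad\dot\nu=\n L,\qquad\dot A=\n^2L+LA^2 .
\]
Differentiating $x_*\xi=J\nu$ gives $\dot\xi=LA\xi+\p\n L$. Hence
\[
\partial_t\big(h(\xi,\xi)\big)=\n^2L(\xi,\xi)+L|A\xi|^2-\n_VL .
\]
Subtracting this from $\dot H=\Delta L+L|A|^2$ yields $\cL L=0$.

By \eqref{Structure},
\[
\n_XL=\tr_{\cH}\n_Xh+h(V,X).
\]
We also have $\dot s=-L+\n_{x^\top}L$, $\n s=Ax^\top$ and $\n^2s=\n_{x^\top}h+h-sA^2$. Thus
\[
\Delta_{\cH}s+\n_Vs=\n_{x^\top}L+L-qs,
\]
which gives $\cL s=-2L$.

For \eqref{Ev-A}, we obtain from \eqref{Structure} that
\[
\n^2_{X,X}\xi=h(X,\xi)AX-|AX|^2\xi+\p(\n_XA)X .
\]
Differentiating $L=H-h(\xi,\xi)$ twice, we find
\begin{align*}
\n^2L(X,X)={}&\tr_{\cH}\n^2_{X,X}h-4\n h(X,\xi,\p AX)-2h(\p AX,\p AX)\\
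&-2h(X,\xi)\ip{A\xi}{AX}+2h(\xi,\xi)|AX|^2+(\n_Vh)(X,X).
\end{align*}
Simons' identity
\[
(\n^2_{X,X}h)(Y,Y)=(\n^2_{Y,Y}h)(X,X)+h(X,X)|AY|^2-h(Y,Y)|AX|^2,
\]
summed over $Y=e_a$, shows that
\[
\tr_{\cH}\n^2_{X,X}h=(\Delta_{\cH}h)(X,X)+q\,h(X,X)-L|AX|^2 .
\]
Now insert both formulas into $\dot A=\n^2L+LA^2$.
\end{proof}

\subsection*{Extreme principal curvatures}
All our estimates for principal curvatures come from the next lemma.

\begin{lemma}\label{Touch}
Let $w$ be a smooth function on $M\times[t_0,t_1]$ and put $S=A-w\,\mathrm{Id}$. Suppose that $S\geq0$ everywhere and that $Se=0$ for a unit vector $e$ at a point $(p,t_1)$. Then at this point, for every $W\in T_pM$,
\begin{equation}\label{Touch-W}
\begin{split}
\cL w\geq{}&-4w\,\n h(e,\p e,W)+4w\ip{W-\xi}{e}\n_{\p e}w\\
&+2w^2\big(S(\xi,\xi)-S(\p e,\p e)-|\p e|^2S(W-\xi,W-\xi)\big).
\end{split}
\end{equation}
In particular,
\begin{equation}\label{Touch-0}
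\cL w\geq-4w\ip{\xi}{e}\n_{\p e}w+2w^2\big(h(Pe,Pe)-h(\p e,\p e)\big).
\end{equation}
If instead $S\leq0$, both inequalities are reversed.
\end{lemma}

\begin{proof}
Let $Y=w(W-\xi)$. Choose a time independent vector field $E$ with $E=e$ and $\n_XE=\ip{X}{\p e}Y$ at $(p,t_1)$. The function $S(E,E)$ is non-negative and vanishes at $(p,t_1)$. Using $Se=0$ and $\p e\in\cH$, we obtain there
\begin{align*}
0\geq\cL\big(S(E,E)\big)={}&\ip{(\cL A)e}{e}-\cL w-4(\n_{\p e}S)(e,Y)-2|\p e|^2S(Y,Y).
\end{align*}
Here
\[
(\n_{\p e}S)(e,Y)=\n h(e,\p e,Y)-\ip{e}{Y}\n_{\p e}w .
\]
Since $Ae=we$ and $|\p e|^2+\ip{e}{\xi}^2=1$, equation \eqref{Ev-A} reads
\[
\ip{(\cL A)e}{e}=-4w\,\n h(e,\p e,\xi)+2w^2\big(S(\xi,\xi)-S(\p e,\p e)\big).
\]
This proves \eqref{Touch-W}. For $W=0$, the last bracket in \eqref{Touch-W} equals
\[
\ip{e}{\xi}^2S(\xi,\xi)-S(\p e,\p e)=S(Pe,Pe)-S(\p e,\p e),
\]
and \eqref{Touch-0} follows because $|Pe|=|\p e|$. If $S\leq0$, then $\cL(S(E,E))\geq0$ at $(p,t_1)$, and the rest is unchanged.
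\end{proof}

\section{Curvature estimates and contraction to a point}

In this section $M_t$ is a smooth solution of \eqref{Flow} with $M_0$ strictly convex.

\begin{prop}\label{Convexity}
The function $\min_{M_t}\kappa_1$ is non-decreasing.
\end{prop}

\begin{proof}
Let $w$ be a constant with $0<w<\min_{M_{t_0}}\kappa_1$, and suppose that $\kappa_1$ reaches $w$ for the first time at $t_1>t_0$. Since $\cL w=-qw$, inequality \eqref{Touch-0} gives
\[
0<q\leq2w\big(h(\p e,\p e)-h(Pe,Pe)\big).
\]
In particular $Pe\neq0$. Let $\alpha,\beta\geq w$ be the values of $h$ on the unit vectors in the directions of $Pe$ and $\p e$, respectively. The last inequality implies $q<2w\beta$. But these two vectors are orthogonal and lie in $\cH$, so $q\geq\alpha^2+\beta^2\geq2w\beta$. This is a contradiction.
\end{proof}

\begin{prop}\label{Upper}
Suppose that $B_{2\rho}(0)\subset\Omega_t\subset B_{R_0}(0)$ for $0\leq t<t_1<\infty$. Then $|A|$ is bounded on $[0,t_1)$ in terms of $n,\rho,R_0,t_1$ and $\max_{M_0}|A|$.
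\end{prop}

\begin{proof}
By convexity $s\geq2\rho$, and by \eqref{Ev-L},
\[
\cL(s-\rho)=\rho q-2L .
\]
Following \cite{Tso}, let $Z=L/(s-\rho)$. At a spatial maximum of $Z$,
\[
\dot Z\leq\frac{Z}{s-\rho}\Big(2L-\frac{\rho}{2n}L^2\Big),
\]
which is negative if $Z>4n/\rho^2$. Hence $L\leq L_0$ for a controlled constant $L_0$, and convexity gives
\begin{equation}\label{Horizontal}
0\leq PAP\leq L_0 .
\end{equation}

To bound the remaining components of $A$, let $w=\Lambda e^{\mu t}(s-\rho)$. Here $\Lambda\geq4L_0/\rho$ is chosen so that $A<w$ initially, and
\[
\mu\rho>2L_0+32R_0^2L_0^2/\rho .
\]
Suppose that the largest principal curvature reaches $w$ for a first time, with unit eigenvector $e$. Put $c=\ip{e}{\xi}$. The reversed form of \eqref{Touch-0} gives
\begin{equation}\label{Upper-1}
\cL w\leq-4\Lambda e^{\mu t}wc\,\ip{A\p e}{x}+2w^2h(Pe,Pe).
\end{equation}
We have $w|Pe|=|PAe|\leq\sqrt q$, so the last term is at most $2L_0q$. Since $h(\p e,e)=0$, we also have $c\,h(\p e,\xi)=-h(\p e,Pe)$. Together with \eqref{Horizontal}, this yields
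\[
|c|\,|A\p e|\leq|PA\p e|+|h(\p e,Pe)|\leq2L_0|Pe| .
\]
Dividing \eqref{Upper-1} by $\Lambda e^{\mu t}$, we arrive at
\[
\mu\rho+\rho q-2L_0\leq8R_0L_0\sqrt q+\tfrac12\rho q\leq\rho q+32R_0^2L_0^2/\rho .
\]
This contradicts the choice of $\mu$. Hence $0<A<w$ on $[0,t_1)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Point}]
Lemma \ref{Continuation} provides a solution, and it is strictly convex by Proposition \ref{Convexity}. Comparison with an enclosing sphere gives $T<\infty$. The bodies $\overline\Omega_t$ decrease to a non-empty compact set $\Omega_T$.

If $\Omega_T$ had an interior point, we could take it as the origin. Proposition \ref{Upper} would then bound $\|u\|_{C^2}+\|u^{-1}\|_{C^0}$ on $[0,T)$, and Lemma \ref{Continuation} would extend the solution. So $\Omega_T$ has empty interior.

Let $\kappa_0=\min_{M_0}\kappa_1$. By Proposition \ref{Convexity} and Blaschke's rolling theorem \cite[Sec.~3.2]{Schneider}, each $\overline\Omega_t$ is an intersection of closed balls of radius $1/\kappa_0$. The same is then true of $\Omega_T$. Any such ball that contains two points at distance $d$ also contains the ball of radius $\kappa_0d^2/8$ about their midpoint. Hence $\Omega_T$ is a single point.
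\end{proof}

\section{Circular hypersurfaces and round points}

In this section $M_t$ is a strictly convex, circular solution of \eqref{Flow}. The field $K=Jx$ is tangent to $M_t$ and generates the circle action. As $\nu$ is equivariant, we have $D_K\nu=J\nu$. Thus
\begin{equation}\label{Killing}
AK=\xi,\qquad\n_XK=\p X,\qquad\ip{K}{\xi}=s>0 .
\end{equation}
Differentiating the first identity gives
\begin{equation}\label{Killing-2}
(\n_XA)K=\p AX-A\p X .
\end{equation}
The last identity in \eqref{Killing} says that $\cH$ is transversal to the orbits. The parametrization \eqref{Flow} commutes with the action, so on invariant functions $\cL$ descends to a strictly parabolic operator on $M/\Sp^1\cong\C\mathbb P^n$.

\subsection*{The pinching estimate}

\begin{lemma}\label{Key}
In the situation of Lemma \ref{Touch}, with $S\geq0$, we have at $(p,t_1)$
\[
\cL w\geq4w^3|\nu-wx|^2 .
\]
\end{lemma}

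\begin{proof}
At this point $w=\kappa_1>0$. Take $W=wK$ in \eqref{Touch-W}. By \eqref{Killing}, $W-\xi=-SK$. This vector is orthogonal to $e$, so the term containing $\n w$ vanishes. By \eqref{Killing-2} we have $(\n_eA)K=-S\p e$, and hence
\[
\n h(e,\p e,K)=-S(\p e,\p e).
\]
Therefore
\[
\cL w\geq2w^2\big(S(\p e,\p e)+S(\xi,\xi)-|\p e|^2\ip{S^3K}{K}\big).
\]
Since $\xi=(S+w)K$ and $S\geq0$,
\[
S(\xi,\xi)=\ip{S(S+w)^2K}{K}\geq\ip{S^3K}{K}+2w|SK|^2 .
\]
The claim follows from $|\p e|\leq1$ and $SK=J(\nu-wx)$.
\end{proof}

\begin{prop}\label{Pinching}
The function $\delta(t)=\min_{M_t}\kappa_1/L$ is non-decreasing. If it is constant on an open interval, then on this interval the $M_t$ are spheres centred at the origin.
\end{prop}

\begin{proof}
We first show that if $\cL w=0$ on $[t_0,t_1]$ and $w\leq\kappa_1$ at time $t_0$, then $w\leq\kappa_1$ on $[t_0,t_1]$. For $C>\max q$ and $\ep>0$, the function $w_\ep=w-\ep e^{Ct}$ satisfies $\cL w_\ep<0$. By Lemma \ref{Key} it cannot reach $\kappa_1$ for a first time, and we let $\ep\to0$. Applying this to $w=\delta(t_0)L$ proves the monotonicity.

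Now suppose that $\delta$ is constant on an open interval $I$. If $\kappa_1\not\equiv\delta L$ at some $t_0\in I$, choose a smooth invariant function $\eta_0\not\equiv0$ with $0\leq\eta_0\leq\kappa_1-\delta L$. Solve $\cL\eta=0$ on the quotient, with $\eta=\eta_0$ at time $t_0$. By the strong maximum principle, $\eta>0$ at later times. By the first paragraph, $\kappa_1\geq\delta L+\eta$, which contradicts the constancy of $\delta$.

Hence $\kappa_1\equiv\delta L$ on $M\times I$. Lemma \ref{Key} now applies to $w=\delta L$ at every point and gives $\nu=\kappa_1x$. So $|x|$ is constant on each $M_t$.
\end{proof}

\subsection*{Convergence to the sphere}
Let $r$ and $R$ be the minimum and maximum of $|x|$ on $M_t$.

\begin{lemma}\label{Radii}
There is a constant $C=C(n,\delta(0))$ such that $R\leq Cr$ and $|A|\leq C/r$.
\end{lemma}

\begin{proof}
Write $\delta=\delta(0)$. By \eqref{Killing} we have $\kappa_1|x|\leq|AK|=1$, so
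\begin{equation}\label{L-bound}
L\leq\frac1{\delta|x|}\leq\frac1{\delta s}.
\end{equation}
By the min-max principle, every principal curvature except the largest is at most $L$. Thus $\det A\leq HL^{2n}$. Minkowski's formula and the change of variables by the Gauss map give
\[
(2n+1)|M_t|=\int_{M_t}sH\geq\delta^{2n}\int_{M_t}s^{2n+1}\det A\geq c_n\delta^{2n}R^{2n+1}.
\]
In the last step we used $s\geq\max(0,\ip{x_1}{\nu})$ for a point $x_1\in M_t$ with $|x_1|=R$.

Let $\nu_0$ be the normal at a point where $|x|=r$. By convexity and symmetry, $\ip{z}{e^{i\theta}\nu_0}\leq r$ for all $z\in\Omega_t$ and all $\theta$. So $\Omega_t$ lies in the product of a disc of radius $r$ in $\C\nu_0$ and a ball of radius $R$ in $(\C\nu_0)^\perp$. Surface area is monotone under inclusion of convex bodies, hence $|M_t|\leq C_nrR^{2n}$. This proves $R\leq Cr$.

By \eqref{L-bound}, $|PAP|\leq C/r$. Inserting $K=s\xi+PK$ into $AK=\xi$, we find
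\[
s\,PA\xi=-PAPK,\qquad s\,h(\xi,\xi)=1-\ip{PA\xi}{PK}.
\]
Since $s\geq r$ and $|K|\leq R$, these identities bound the other components of $A$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Round}]
The symmetry is preserved, so $o=0$. Comparison with spheres and Theorem \ref{Point} give
\begin{equation}\label{Spheres}
r^2\leq4n(T-t)\leq R^2 .
\end{equation}
Let $t_j\to T$ and $\lambda_j=(4n(T-t_j))^{-1/2}$, and consider the solutions
\[
M^j_t=\lambda_jM_{T+\lambda_j^{-2}t},\qquad-\lambda_j^2T\leq t<0 .
\]
Let $u^j$ be the corresponding solutions of \eqref{Scalar}. By Lemma \ref{Radii} and \eqref{Spheres}, the quantities $\|u^j\|_{C^2}$, $1/u^j$ and $|\partial_tu^j|$ are bounded on compact subintervals of $(-\infty,0)$, uniformly in $j$. In particular, $\n u^j$ is uniformly H\"older continuous in space and time.

For invariant $u$ the kernel of $a$ is spanned by $JDu$, and $\ip{JDu}{Jz}=2u>0$. So $a$ is positive definite on $(Jz)^\perp$, and the $u^j$ solve uniformly parabolic equations on $\C\mathbb P^n$ with uniformly H\"older continuous coefficients. By the Schauder estimates, a subsequence converges smoothly to a convex, circular solution $M^\infty_t$, $t<0$.

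On the limit we have $L\geq0$, and $L>0$ wherever $|x|$ is maximal. Since $\cL L=0$, the strong maximum principle on the quotient gives $L>0$ everywhere. Hence
\[
\min_{M^\infty_t}\frac{\kappa_1}{L}=\lim_{t'\to T}\delta(t')>0\qquad\text{for all }t<0 .
\]
By Proposition \ref{Pinching}, each $M^\infty_t$ is a sphere about the origin, and by \eqref{Spheres} its radius is $\sqrt{-4nt}$. Now $\tilde M_{t_j}=M^j_{-1/4n}$, and the sequence $t_j$ was arbitrary.
\end{proof}

\section{Ellipsoidal limits}

\subsection*{A spectral gap}
For $u=1$ we have $a=g-Jz\otimes Jz$, $\dv a=0$ and $b=0$ in \eqref{Coefficients}. Thus $\cA_1=\Delta_b+4n$, where $\Delta_b=\Delta-(Jz)^2$ is the sub-Laplacian of $\Sp$. On spherical harmonics of bidegree $(j,l)$, the operator $-\Delta_b$ has the eigenvalue
\begin{equation}\label{Spectrum}
(j+l)(j+l+2n)-(j-l)^2=4jl+2n(j+l),
\end{equation}
cf.\ \cite{Folland}. Let $\cE$ be the finite dimensional space spanned by the real affine functions and the functions $\re Q$, with $Q$ any holomorphic quadratic form. By \eqref{Spectrum}, we have $-\Delta_b\geq4n+2$ on $\cE^\perp\subset L^2(\Sp)$.

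For $u$ close to $1$ the tensor $a$ has a different kernel, so it is not bounded below by a multiple of its value at $u=1$. The gap nevertheless persists, because contact structures are stable. We write $\|\cdot\|$ for the norm of $L^2(\Sp)$.

\begin{lemma}\label{Gap}
If $u$ is smooth and $\|u-1\|_{C^4}$ is sufficiently small, then
\begin{equation}\label{Gap-1}
\|\sigma\n f\|^2\geq\big(4n+\tfrac32\big)\|f\|^2\qquad\text{for all smooth }f\in\cE^\perp .
\end{equation}
Moreover, for every $\Lambda$ there is a constant $C_\Lambda$, independent of $u$, such that
\begin{equation}\label{Gap-2}
\|\sigma\n f\|^2\geq\Lambda\|f\|^2-C_\Lambda\|f\|_{W^{-1,2}}^2\qquad\text{for all smooth }f .
\end{equation}
\end{lemma}

\begin{proof}
The image of $a$ is a hyperplane field which is $C^3$-close to the standard contact structure of $\Sp$. Moser's proof of Gray's stability theorem \cite[Thm.~2.2.2]{Geiges} gives a diffeomorphism $\Phi$, $C^2$-close to the identity, that maps the standard structure to this field. The tensors $a$ and $\Phi_*(g-Jz\otimes Jz)$ are uniformly close and have the same image. Hence, with $o(1)\to0$ as $\|u-1\|_{C^4}\to0$,
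\[
\|\sigma\n f\|^2\geq(1-o(1))\int_\Sp(f\circ\Phi)(-\Delta_b)(f\circ\Phi),\qquad\|f\circ\Phi\|=(1+o(1))\|f\| .
\]
For a smooth function $\psi$ we have
\[
\int_\Sp(f\circ\Phi)\psi=\int_\Sp f\hat\psi,\qquad\hat\psi=(\psi\circ\Phi^{-1})\operatorname{Jac}\Phi^{-1},
\]
and $\hat\psi$ is $C^1$-close to $\psi$. So if $f\in\cE^\perp$, the component of $f\circ\Phi$ in $\cE$ has norm $o(1)\|f\|$. This proves \eqref{Gap-1}.

By \eqref{Spectrum}, the eigenfunctions of $-\Delta_b$ with eigenvalue below $4\Lambda$ span a finite dimensional space. By the same formula, the component of $f\circ\Phi$ in this space is bounded by $C_\Lambda\|f\|_{W^{-1,2}}$. This proves \eqref{Gap-2}.
\end{proof}

\subsection*{The normalized equation}
Let $Z_i$ be the vector fields on $\Sp$ given by a basis of $\mathfrak u(n+1)$. They are Killing fields and they span $T\Sp$. For a word $I=(i_1,\dots,i_m)$ put $f_I=Z_{i_1}\cdots Z_{i_m}f$, and use the same notation for iterated Lie derivatives of tensors. Then
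\[
\|f\|_m^2=\sum_{|I|\leq m}\|f_I\|^2
\]
defines a norm on $W^{m,2}(\Sp)$. The $Z_i$ commute with $\n$ and preserve both $\cE$ and $\cE^\perp$. Fix $k$ so large that $W^{k,2}\subset C^{[k/2]+4}$.

Suppose that $M_t$ is close to a sphere after rescaling. By the implicit function theorem, we can write
\[
\Omega_t=y(t)+\rho(t)\{u<1\}
\]
with $u-1$ orthogonal to the affine functions. Indeed, at the unit sphere a variation $(y',\rho')$ changes $u$ by $2\ip{y'}{z}+2\rho'$. We decompose
\[
u=1+\re Q+v,\qquad v\in\cE^\perp,
\]
and introduce the time $\tau$ by $d\tau=\rho^{-2}dt$, $\tau(0)=0$. We have $\cA_u(1+\re Q)=4nu$ exactly. The computation leading to \eqref{Scalar} therefore gives
\begin{equation}\label{Normalized}
\partial_\tau u=\cA_uv+\lambda u+\sqrt u\,\ip{\zeta}{Du},\qquad\lambda=4n+2\rho\dot\rho,\quad\zeta=\rho\dot y .
\end{equation}
Let $\ep=\|u-1\|_k$ be small. The left-hand side of \eqref{Normalized} is orthogonal to the affine functions, and the last two terms are a small perturbation of $\lambda+2\ip{\zeta}{z}$. Projecting onto the affine functions, and then onto $\cE$, we obtain
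\begin{equation}\label{Parameters}
|\lambda|+|\zeta|+|\partial_\tau Q|\leq C\|v\|_k .
\end{equation}

\begin{lemma}\label{Energy}
There is $\ep_1=\ep_1(n)>0$ such that, as long as $\ep\leq\ep_1$,
\[
\|v(\tau)\|_k\leq e^{-\tau}\|v(0)\|_k,\qquad\|v(\tau)\|_m\leq C_me^{-\tau}\quad\text{for all }m>k .
\]
The constants $C_m$ may depend on the initial hypersurface.
\end{lemma}

\begin{proof}
Put $\cD_m^2=\sum_{|I|\leq m}\|\sigma\n v_I\|^2$. We claim that for $|I|\leq k$, modulo $\cE$,
\begin{equation}\label{Differentiated}
\partial_\tau v_I=\cA_uv_I+\ip{Y^I}{\n v_I}+F^I,
\end{equation}
where
\begin{equation}\label{Errors}
\|Y^I\|_{C^1}\leq C\ep,\qquad\|F^I\|\leq C\ep\,(\|v\|_k+\cD_k).
\end{equation}

The commutator $(\cA_uv)_I-\cA_uv_I$ is a sum of terms
\[
a_{I'}\cdot\n^2v_{I''},\qquad b_{I'}\cdot\n v_{I''},\qquad4n\,u_{I'}v_{I''},
\]
with $|I'|\geq1$ and $|I'|+|I''|=|I|$. By equivariance, each term in the chain rule expansion of $a_{I'}$, $b_{I'}$ or $\sigma_{I'}$ contains a derivative of $u$ as a factor. In every product, all factors but one have order at most $[k/2]+3$ and can be estimated in $C^0$. So the terms with no derivative of order $k+1$ have norm at most $C\ep\|v\|_k$. Derivatives of order $k+1$ occur only if $|I|=k$, and they do so in two ways.

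(i) If $|I'|=1$, then $a_{I'}=\sigma\sigma_{I'}+\sigma_{I'}\sigma$ with $|\sigma_{I'}|\leq C\ep$. Since the $Z_i$ span $T\Sp$,
\[
|a_{I'}\cdot\n^2v_{I''}|\leq C\ep\Big(\sum_i|\sigma\n Z_iv_{I''}|+|\n v_{I''}|\Big),
\]
which is allowed in $F^I$.

(ii) If $I'=I$, the terms of top order are $\ip{Y}{\n u_I}$, where
\[
Y=\partial_pa^{ij}\n_{ij}v+\partial_pb^i\n_iv,\qquad\|Y\|_{C^1}\leq C\|v\|_k .
\]
We write $u_I=v_I+(\re Q)_I$. The first part contributes to $Y^I$. The second has norm at most $C\ep\|v\|_k$, because all norms on $\cE$ are equivalent.

Modulo $\cE$, the last two terms of \eqref{Normalized} equal
\[
\lambda(u-1)+2(u^{3/2}-1)\ip{\zeta}{z}+\sqrt u\,\ip{\zeta}{\n u}.
\]
By \eqref{Parameters}, their derivatives of order at most $k$ have norm at most $C\ep\|v\|_k$, apart from $\sqrt u\,\ip{\zeta}{\n u_I}$ with $|I|=k$. That term is treated as in (ii). This proves the claim.

Multiply \eqref{Differentiated} by $v_I\in\cE^\perp$ and integrate by parts. Since $\dv a$ and $b$ vanish for $u=1$, we have
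\[
\int_\Sp v_I\,\cA_uv_I\leq-\|\sigma\n v_I\|^2+(4n+C\ep)\|v_I\|^2 .
\]
Summing over $I$ and using \eqref{Errors} and \eqref{Gap-1}, we obtain for small $\ep_1$
\[
\frac12\frac{d}{d\tau}\|v\|_k^2\leq-(1-C\ep)\cD_k^2+(4n+C\ep)\|v\|_k^2\leq-\|v\|_k^2 .
\]

Now let $m>k$ and suppose that $\|v\|_{m-1}\leq Ce^{-\tau}$. Then $u$ is bounded in $C^{[m/2]+3}$. The same argument gives \eqref{Differentiated} and \eqref{Errors} for $|I|\leq m$, with $m$ in place of $k$ and a constant $C$ in place of $C\ep$. Hence
\[
\frac{d}{d\tau}\|v\|_m^2\leq-\cD_m^2+C\|v\|_m^2\leq-4\|v\|_m^2+C'\|v\|_{m-1}^2,
\]
where we used \eqref{Gap-2} with $\Lambda=C+4$. The second assertion follows by induction.
\end{proof}

\begin{prop}\label{Local}
If $M_0$ is smooth and sufficiently close to the unit sphere in $C^k$, then $\tilde M_t$ converges smoothly to an ellipsoid $E_{Q_\infty}$, and
\begin{equation}\label{Limit}
|Q_\infty-Q(0)|\leq C(n)\|v(0)\|_k .
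\end{equation}
\end{prop}

\begin{proof}
As long as $\ep\leq\ep_1$, Lemma \ref{Energy} and \eqref{Parameters} give $\ep(\tau)\leq C\ep(0)$. So if $\ep(0)$ is small, the normalization and the bound $\ep<\ep_1$ persist on all of $[0,T)$. By Theorem \ref{Point}, $\rho\to0$ and $y\to o$ as $t\to T$. Since $\partial_\tau\log\rho=-2n+\lambda/2$ is bounded, it follows that $\tau\to\infty$.

Thus $v\to0$ smoothly, and $Q$ converges to a limit $Q_\infty$ that satisfies \eqref{Limit}. Finally, $\partial_t\rho^2=-4n+\lambda$ and $\partial_\tau y=\rho\zeta$, so \eqref{Parameters} gives
\[
\frac{\rho^2}{4n(T-t)}\to1,\qquad\frac{|y-o|}{\rho}\to0 .
\]
Hence $\tilde M_t$ has the same limit as $\{u=1\}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Ellipsoidal}]
Let $M_0$ be strictly convex and circular. By Theorem \ref{Round} there is $t_1<T$ such that $\tilde M_{t_1}$ lies in the interior of the neighbourhood given by Proposition \ref{Local}.

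Let $M^j_0\to M_0$ smoothly. For every $\eta>0$ and all large $j$, the solution $M^j_t$ lies between the solutions starting from $(1\pm\eta)M_0$, for as long as all three exist. The latter two are parabolic rescalings of $M_t$. By Proposition \ref{Upper} and Lemma \ref{Continuation}, the solutions $M^j_t$ therefore exist on $[0,t_1]$, with uniform bounds on all derivatives, and $M^j_{t_1}\to M_{t_1}$ smoothly. So Proposition \ref{Local} applies to a dilate of $M^j_{t_1}$ for large $j$. This shows that (1) holds on an open neighbourhood of $M_0$, and we let $\mathcal U$ be the union of these neighbourhoods.

For (2), fix a small $Q_0\neq0$. As $M_0\to E_{Q_0}$ smoothly, we have $Q(0)\to Q_0$ and $\|v(0)\|_k\to0$. By \eqref{Limit}, $Q_\infty\neq0$ for all $M_0$ in a neighbourhood of $E_{Q_0}$. The union of these neighbourhoods over all small $Q_0\neq0$ has the required property.
\end{proof}

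\end{document}
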